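# Non-empty Stein manifolds without exact Lagrangians: cyclic quotient Milnor fibres and contractible examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lekili and Maydanskiy showed that the rational homology balls $B_{p,q}$, $p>2$, have non-zero symplectic cohomology but contain no closed exact Lagrangian. We determine exactly which Liouville fillings of standard lens spaces have this property. We also construct contractible examples in every dimension $2n\ge4$, with symplectic cohomology non-zero over every field.

## 1. Introduction

A Liouville domain is *non-empty* if its symplectic cohomology is non-zero. By Viterbo's theorem, a closed exact Lagrangian forces non-emptiness. Lekili and Maydanskiy [LM] disproved the converse in dimension four: for $p>2$, the rational homology ball $B_{p,q}$ has no closed exact Lagrangian, yet it contains a Floer-theoretically essential torus and is non-empty.

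### Previous results

The strongest related results known to me are the following.

* Ritter [Ri1] proved that closed exact Lagrangians in ADE Milnor fibres are spheres.
* Adaloglou, Bargalló i Gómez and Hauber [ABH] classified Lagrangian pinwheels in $B_{p,q}$. Buck [Bu] classified Lagrangian spheres in the manifolds $B_{d,p,q}$ defined below. Karabas [Ka] computed the wrapped Fukaya category of $B_{p,1}$. These results concern the smoothing of a single T-singularity.
* Abouzaid–Seidel [AS2] and Lazarev–Sylvan [LS] gave non-empty examples without closed exact Lagrangians in high dimensions. There the Lagrangians are excluded by making symplectic cohomology vanish in characteristic 2.
* Sivek [Si] found a Legendrian knot whose characteristic algebra over $\mathbb F_2$ is non-zero but has no finite-dimensional representation. This kind of property obstructs closed exact Lagrangians in the trace of the knot (see [CDG]), which is homotopy equivalent to $S^2$.
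* Seidel–Smith [SS] and McLean [McL1] constructed non-empty contractible Stein manifolds, without excluding closed exact Lagrangians.

### New results

The T-singularity $\frac1{dp^2}(1,dpq-1)$, with $\gcd(p,q)=1$, has the Milnor fibre
$$B_{d,p,q}=\{2xy+z^{dp}=1\}/\mathbb Z_p ,$$
where $\mathbb Z_p$ acts with weights $(1,-1,q)$. Thus $B_{1,p,q}=B_{p,q}$, and $p=1$ gives the $A_{d-1}$ Milnor fibre.

A *P-resolution* of a cyclic quotient singularity is a partial resolution with only T-singularities and relatively ample canonical class. P-resolutions index the smoothing components [KSB]. The corresponding Milnor fibres are, up to deformation, all the Liouville fillings of lens spaces with their standard contact structures; see (F) below.

Throughout, Lagrangians are embedded. They are not assumed to be orientable or to have zero Maslov class.

**Theorem A.** *Let $X$ be a Liouville filling of a lens space with its standard contact structure. Let $Y$ be a corresponding P-resolution, with singular points $\frac1{d_ip_i^2}(1,d_ip_iq_i-1)$.*

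1. *The wrapped Fukaya category splits orthogonally: $\mathcal W(X)\simeq\bigoplus_i\mathcal W(B_{d_i,p_i,q_i})$.*
2. *If $Y$ is smooth, then $SH^*(X;k)=0$ for every field $k$. If $Y$ is singular, then $SH^*(X;k)\ne0$ for every field $k$, and $X$ contains a Floer-theoretically essential torus.*
3. *Every closed connected exact Lagrangian in $X$ is $S^2$ or $\mathbb{RP}^2$. A sphere exists if and only if some $d_i\ge2$. A projective plane exists if and only if some $p_i=2$.*

*Hence $X$ is non-empty and has no closed exact Lagrangian exactly when $Y$ is singular and all its singular points have $d_i=1$ and $p_i\ge3$.*

The theorem of [LM] is the case in which $Y$ is the singularity $\frac1{p^2}(1,pq-1)$ itself.

Theorem A also gives simply connected examples with both properties of [LM]. For $b\geq2$, take the chain of curves $(-5,-2,-b)$ and contract the first two to a point $\frac19(1,2)$. The remaining curve has canonical degree $b-\frac53>0$, so this is a P-resolution. By Lemma 3.1, its Milnor fibre is homotopy equivalent to a circle with discs attached by maps of degrees 3 and 1, hence to $S^2$.

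The second theorem removes the topology altogether.

**Theorem B.** *For every $n\ge2$ there is a contractible Weinstein (equivalently, Stein) domain $C_n$ of dimension $2n$ such that:*

1. *$SH^*(C_n;k)\neq0$ for every field $k$;*
2. *$C_n$ contains no closed exact Lagrangian, and neither does $C_n\times M$ for any Weinstein domain $M$.*

*For $n\ge3$, $C_n$ is diffeomorphic to the ball. Moreover, properties 1 and 2 are realised by a four-dimensional Weinstein domain in the homotopy type of any finite connected 2-complex. They are also realised by some Weinstein structure on the smooth manifold underlying any connected Weinstein domain of dimension at least 6.*

No essential torus is claimed in Theorem B. In fact, the proof shows that $\mathcal W(C_n;\mathbb F_2)$ has no non-zero module with finite-dimensional cohomology. To my knowledge, Theorem B is new in every dimension, and Theorem A was previously known only in special cases such as those above.

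## 2. Quoted results

We write $\mathcal W(X)$ for the twisted complexes over the wrapped Fukaya category, and $\mathcal W(X,\Lambda)$ for the version with a stop $\Lambda$. These are defined over a field $k$. They are $\mathbb Z/2$-graded, or $\mathbb Z$-graded when $X$ is polarised. We write $\mathcal W^u(X)$ for the ungraded version over $\mathbb F_2$. Every closed exact Lagrangian $L$ is an object of $\mathcal W^u(X)$, with endomorphism ring $H^*(L;\mathbb F_2)$.

**(W1)** For Weinstein $X$, the cocores of the critical handles generate $\mathcal W(X)$ and $\mathcal W^u(X)$ [CDGG, Theorem 1.1], [GPS1, Theorem 1.13].

**(W2)** For Weinstein $X$, $SH^*(X;k)=0$ if and only if $\mathcal W(X;k)=0$ [Ri2], [CDGG]. Viterbo restriction is unital, so a domain containing a Liouville subdomain with $SH^*\ne0$ has $SH^*\neq0$.

**(W3)** Gluing Weinstein sectors along their boundaries gives a homotopy pushout of wrapped categories. Removing a Legendrian stop gives the quotient by its linking discs [GPS1, Theorems 1.28 and 1.20]. Consequently, if $X'$ is obtained from $X$ by attaching Weinstein handles, then $\mathcal W(X)$ is the quotient of $\mathcal W(X')$ by the new critical cocores. The cocore of a critical handle is the image of the linking disc of its attaching sphere.

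**(W4)** For Weinstein $X$ and $M$, the image of the Künneth functor generates $\mathcal W(X\times M)$ [GPS1]. Also $SH^*(X\times M;k)\cong SH^*(X;k)\otimes SH^*(M;k)$ [Oa].

**(N)** Let $N$ be a Liouville subdomain of an exact symplectic manifold, and let $J$ be of contact type along $\partial N$. A compact connected $J$-curve outside $\operatorname{int}N$ with boundary on $\partial N$ is constant [AS1, Lemma 7.2].

**(F)** Every Liouville filling of a standard lens space is orientation-preservingly diffeomorphic to a Milnor fibre of the corresponding singularity [Li], [NPP]. Its oriented diffeomorphism type determines its symplectic deformation type [Li], [BO]. Since lens spaces are planar, this determines its Liouville deformation type [LVW].

Both proofs start from the subcritical domain
$$Q=\{\mu_1^2+\mu_2^2\le1\}\subset T^*S^1\times\mathbb C,\qquad \lambda=\mu_1d\theta_1+\mu_2d\theta_2 .$$
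Here $(\theta_1,\mu_1)\in T^*S^1$ and $\sqrt{2\mu_2}\,e^{i\theta_2}\in\mathbb C$. The domain $Q$ is diffeomorphic to $S^1\times B^3$.

## 3. Proof of Theorem A

### 3.1 A handle decomposition

Let $p\geq 1$ and $q$ be coprime. The torus in $\partial Q$ over the ray $\mathbb R_+(q,p)$ of the $\mu$-plane is foliated by the Legendrian circles $q\theta_1+p\theta_2=\text{const}$. We call them *leaves of slope $q/p$*. They have direction $(p,-q)$, and their contact framing is the torus framing.

Let $\mathbf v=(d_i,p_i,q_i)_{i=1}^r$ satisfy $q_1/p_1<\dots<q_r/p_r$. Define $X(\mathbf v)$ by attaching Weinstein handles to $Q$ along $d_i$ leaves of slope $q_i/p_i$, for each $i$. The shear $\mu_1\mapsto\mu_1+\mu_2$, $\theta_2\mapsto\theta_2-\theta_1$ preserves $\lambda$ and raises all slopes by 1. So we may assume that $q_i>p_i$ for all $i$.

For $r=1$ we obtain $B_{d,p,q}$, as in [LM, §3.2]. Indeed, pass to the $p$-fold cover $\theta_1=p\phi$ and put $\psi=\theta_2+q\phi$. The leaves lift to $dp$ copies of the zero section of $T^*S^1$, lying in distinct pages $\psi=\text{const}$. This is the Lefschetz presentation of the $A_{dp-1}$ Milnor fibre. The deck transformation rotates the fibre by $2\pi/p$ and the base by $2\pi q/p$, as required. The case $d=p=1$ gives the standard ball.

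**Lemma 3.1.** *The filling $X$ is Liouville deformation equivalent to some $X(\mathbf v)$, where $\mathbf v$ lists the types of the torus-fixed points of $Y$. Smooth fixed points are listed with $d=p=1$.*

*Proof.* The surface $Y$ is toric, and the Milnor fibre is obtained by replacing its singular points with the $B_{d_i,p_i,q_i}$ [KSB, §3]. Let $e_0,\dots,e_r$ be the primitive edge directions of its moment polygon, traversed anticlockwise. Let $E_1,\dots,E_{r-1}$ be the curves over the compact edges. The type of the $i$th vertex says that, for a primitive vector $u_i$,
$$e_i=e_{i-1}+d_ip_iu_i,\qquad \det(e_{i-1},u_i)=\det(e_i,u_i)=p_i .$$
Both primitive inward conormals at this vertex take the value 1 on $u_i/p_i$. Since $-K_Y$ is the sum of the toric divisors, the toric intersection formula gives
$$\frac{u_{i+1}}{p_{i+1}}-\frac{u_i}{p_i}=(K_Y\cdot E_i)\,e_i. \tag{1}$$

The Milnor fibre has an almost toric fibration in which the $i$th vertex is replaced by $d_i$ nodes in the direction $u_i$ [Sy], [Ev]. The boundary of the base is now a straight line. Identify a neighbourhood of it with a neighbourhood of $\{\mu_2=0\}$ in the upper half-plane, so that each $e_i$ becomes $(1,0)$. Write $u_i=(q_i,p_i)$ in these coordinates. By (1),
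$$q_{i+1}/p_{i+1}-q_i/p_i=K_Y\cdot E_i>0 .$$

Smoothly, the total space is $Q$ with one 2-handle for each node. The handle is attached along the vanishing cycle, which has direction $(p_i,-q_i)$, with framing one less than the torus framing. The inequality shows that these circles occur in the same order as the leaves defining $X(\mathbf v)$. Thus $X$ and $X(\mathbf v)$ are orientation-preservingly diffeomorphic.

Legendrian surgery on a leaf amounts to cutting along its torus and regluing by the linear Dehn twist that preserves the leaves. Hence the contact structure on the lens space $\partial X(\mathbf v)$ is $T^2$-invariant. It is tight, so it is the standard one by the classification of toric contact manifolds [Le]. Now apply (F). ∎

From now on $X=X(\mathbf v)$. Index the individual 2-handles by $j$, and write $q(j)/p(j)$ for their slopes. For $R=\mathbb Z$ or $\mathbb F_2$,
$$H_2(X;R)=\Big\{(n_j):\ \sum_j n_j\,p(j)=0\text{ in }R\Big\}, \tag{2}$$
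where $n_j$ is the intersection number with the $j$th cocore.

### 3.2 The splitting, and parts 1 and 2

**Lemma 3.2.** *Cocores of different slopes have zero wrapped Floer cohomology with each other.*

*Proof.* The Reeb flow on $\partial Q$ preserves $\mu$. Attach thin handles, so that the contact form changes only near the attaching leaves. Between each two consecutive slopes, choose a torus $\mu=\text{const}$ away from the handles. These tori survive in $\partial X$, are Reeb-invariant, and cut $\partial X$ into $r$ pieces.

Cocores of different slopes are disjoint and have boundaries in different pieces. So there are neither intersection points nor Reeb chords between them. ∎

By (W1), $\mathcal W(X)$ is the orthogonal sum of the subcategories generated by the cocores of each slope. The $i$th summand is the quotient by all the others, which is $\mathcal W(B_{d_i,p_i,q_i})$ by (W3). A smooth fixed point contributes $\mathcal W(B^4)=0$. This proves part 1. With (W2), it also proves part 2 when $Y$ is smooth.

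If $Y$ is singular, then $X$ has a Weinstein subdomain $B$ which is either $B_{p,q}$ with $p\ge2$, or $B_{2,1,q}=D^*S^2$. By [LM], $SH^*(B;k)\ne0$ for every $k$, so $SH^*(X;k)\neq0$ by (W2).

Also by [LM], $B$ contains a monotone torus $T$ whose pearl complex has cohomology $H^*(T;\mathbb F_2)$. Choose $J$ on $X$ of contact type along $\partial B$. By (N), all $J$-discs with boundary on $T$ lie in $B$. The non-constant ones therefore have Maslov index at least 2, proportional to their area, and the pearl complex of $T$ in $X$ equals the one in $B$. So the Floer cohomology of $T$ in $X$ is defined for this $J$ and is non-zero. This is the sense in which $T$ is essential, and it proves part 2.

**Corollary 3.3.** *If $L\subset X$ is a closed connected exact Lagrangian, then $[L]\in H_2(X;\mathbb F_2)$ is supported on handles of a single slope.*

*Proof.* The category $\mathcal W^u(X)$ splits in the same way. The ring $H^*(L;\mathbb F_2)$ has no idempotents other than 0 and 1, so $L$ lies in one summand. Its Floer cohomology with a cocore of any other slope vanishes. Hence its intersection number with that cocore is even. ∎

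### 3.3 Only spheres and projective planes occur

The next argument follows the Viterbo–Eliashberg obstruction to Lagrangians in uniruled manifolds; compare [McL2].

**Lemma 3.4.** *$X$ contains no closed connected exact Lagrangian $L$ with $\chi(L)\le0$.*

*Proof.* *Compactification.* Let $\rho_0,\rho_1$ generate the cone of the toric singularity. Complete this cone to a fan in which all other cones are smooth and $\rho_0,\rho',-\rho_0$ are consecutive rays. Give the resulting projective surface a toric Kähler form, and replace a conical neighbourhood of its singular point by a rescaled copy of $X$.

We obtain a closed symplectic manifold $(\bar X,\omega)$. It contains the union $\Delta$ of the toric curves that miss the singular point. The curve $F$ corresponding to $\rho'$ is a sphere of square zero. It meets the curve $S$ corresponding to $-\rho_0$ once, and meets no other component of $\Delta$. Since $\bar X\setminus\Delta$ deformation retracts to $X$, the Liouville form extends to a primitive of $\omega$ on $\bar X\setminus\Delta$.

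*Spheres.* By McDuff [McD], $b^+(\bar X)=1$, and for every compatible $J$ each point lies on a stable $J$-sphere of class $[F]$. Take $J$ standard near $\Delta$. Each irreducible component $A$ of such a curve has $A\cdot F\geq0$, and hence $A\cdot F=0$.

Since $b^+=1$, either $A^2<0$ or $[A]$ is a positive multiple of $[F]$. In the second case the multiple is the integer $A\cdot S$, so by area $A$ is the whole curve. There are only countably many irreducible curves of negative square, since there is at most one in each class. So a dense set of points lie on irreducible $J$-spheres of class $[F]$ not contained in $\Delta$. By positivity of intersections, each such sphere meets $\Delta$ exactly once.

*Neck-stretching.* Suppose that $L$ exists. Give it a flat or hyperbolic metric, so that it has no contractible closed geodesic. Choose a Weinstein neighbourhood $N$. Since $L$ is exact, we may change the primitive by an exact form so that it is canonical on $N$.

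Stretch the neck along a cosphere bundle inside $N$, obtaining almost complex structures $J_\nu$. Choose $J_\nu$-spheres $u_\nu$ as above, through points converging to a point of $L$.

Let $N'\subset N$ be a disc bundle whose boundary lies in the neck and is transverse to $u_\nu$. By (N), every component of $u_\nu^{-1}(\bar X\setminus\operatorname{int}N')$ contains the single point $u_\nu^{-1}(\Delta)$. This subsurface of $S^2$ is therefore connected, so $u_\nu^{-1}(N')$ is a union of discs. Hence every loop on $u_\nu$ lying in the neck is contractible in $N$.

The spheres $u_\nu$ have fixed area and cross the whole neck. By SFT compactness [BEHWZ] (Morse–Bott in the flat case), some such loops converge to a closed Reeb orbit. This orbit projects to a contractible closed geodesic, a contradiction. ∎

### 3.4 A negative definite embedding

For coprime $q>p\geq1$, run the Euclidean algorithm:
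$$r_{-1}=q,\quad r_0=p,\quad r_{s-1}=a_sr_s+r_{s+1},\quad r_l=1,\quad r_{l+1}=0 .$$
The *multiplicity sequence* of $q/p$ consists of $r_s$ repeated $a_s\geq1$ times, for $0\le s\le l$. The sum of the squares of its entries is $pq$.

**Lemma 3.5.** *There is a smooth orientation-preserving embedding $X\subset Z=\#^N\overline{\mathbb{CP}}{}^2$ which induces, in the coordinates (2), the map*
$$(n_j)\longmapsto\sum_jn_j(f_j+m_j).$$
*Here the $f_j$ are distinct members of a standard basis of $H_2(Z)$, and the $m_j$ lie in the span of the other members. The vector $m_j$ depends only on the slope of the $j$th handle, and its non-zero coordinates form the multiplicity sequence of that slope.*

*Proof.* Attach a 2-handle to $Q$ along the circle $\mu=(-1,0)$ to obtain $B^4\subset\mathbb C^2$, with $\theta_1,\theta_2$ as angular coordinates. The attaching leaves become $(p(j),-q(j))$ torus knots with framings $-p(j)q(j)-1$. They lie on concentric tori, with larger slopes closer to the $z_1$-axis. This link is the mirror image of the link of the plane curve germ with branches
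$$z_2^{p(j)}=c_jz_1^{q(j)},$$
where the $c_j$ are distinct unit complex numbers.

In a second ball containing this germ, blow up torus-fixed points until every ray $(p_i,q_i)$ belongs to the fan. The strict transforms of the branches are then disjoint smooth discs. A blow-up at a branch with exponents $a\le b$ has multiplicity $a$ and replaces the exponents by $a,b-a$. So the vector $m_j$ of multiplicities of the $j$th branch has the stated form.

Blow up one further general point on each disc, with exceptional class $f_j$. Glue the two balls to obtain $Z$. The $j$th disc, capped by a Seifert surface and suitably oriented, has class $f_j+m_j$, of square $-1-p(j)q(j)$. Thus neighbourhoods of the discs are 2-handles attached to the first ball with the required framings. ∎

The proof of the next lemma uses rational blow-up, as in the study of Lagrangian projective planes in [ShS].

**Lemma 3.6.** *If $L\subset X$ is a Lagrangian $\mathbb{RP}^2$, then its class in $H_2(Z;\mathbb F_2)$ is a sum of exactly three basis vectors.*

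*Proof.* The class has odd square, so it is non-zero. Let $w$ be the number of basis vectors in it. Let $V$ be the complement in $Z$ of an open Weinstein neighbourhood of $L$. The sequence of the pair $(Z,V)$ reads
$$0\to H_2(V)\to H_2(Z)\xrightarrow{\ \cdot[L]\ }\mathbb Z/2\to H_1(V)\to0 .$$
The middle map is onto. Hence $H_1(V)=0$, and $H_2(V)$ is a lattice of discriminant 4 with exactly $2(N-w)$ vectors of square $-1$.

The oriented boundary of $D^*\mathbb{RP}^2$ also bounds the disc bundle of Euler number $-4$ over $S^2$. Gluing this bundle to $V$ gives a closed smooth negative definite manifold with $b_2=N+1$. Its intersection form is diagonal by Donaldson's theorem [Do].

The class $E$ of the $(-4)$-sphere is primitive, because its meridian bounds in $V$. So $E=(1,1,1,1,0,\dots,0)$ in a suitable standard basis. The lattice $E^\perp$ has discriminant 4 and contains $H_2(V)$ with finite index, so the two are equal. It has exactly $2(N-3)$ vectors of square $-1$. Thus $w=3$. ∎

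### 3.5 Proof of part 3

The first assertion is Lemma 3.4.

*Spheres.* Suppose that $d_i\ge2$. In the $A_{d_ip_i-1}$ Milnor fibre, take the matching sphere over the segment joining two adjacent critical values. It is disjoint from its other $\mathbb Z_{p_i}$-translates, so it descends to a Lagrangian sphere in $B_{d_i,p_i,q_i}\subset X$.

Conversely, a Lagrangian sphere has square $-2$. By Lemma 3.5, its class satisfies
$$2=\sum_jn_j^2+\Big|\sum_jn_jm_j\Big|^2,$$
where $|\cdot|$ is the Euclidean norm. By (2), at least two of the $n_j$ are non-zero. So exactly two are, say $n_j=1$ and $n_{j'}=-1$, with $p(j)=p(j')$ and $m_j=m_{j'}$. Since $|m_j|^2=p(j)q(j)$, these two handles have the same slope. Hence some $d_i\geq2$.

*Projective planes.* If $p_i=2$, then $X$ contains $B_{2,1}=D^*\mathbb{RP}^2$.

Conversely, let $L$ be a Lagrangian $\mathbb{RP}^2$. By Corollary 3.3, $[L]$ is the sum of $c$ handles of a single slope $q/p$. Let $o$ be the number of odd entries in the multiplicity sequence of $q/p$. By Lemma 3.5, the image of $[L]$ in $H_2(Z;\mathbb F_2)$ has $c$ non-zero coordinates if $c$ is even, and $c+o$ if $c$ is odd. Lemma 3.6 now shows that $c$ is odd and $o\le2$.

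By (2), $p$ is even, so $l\ge1$. The entry 1 occurs $r_{l-1}\ge2$ times in the multiplicity sequence. Hence $r_{l-1}=2$, and all of $r_0,\dots,r_{l-1}$ are even. Consecutive remainders are coprime, so $l=1$ and $p=2$. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

Call a Weinstein domain $X$ *paradoxical* if $\mathcal W(X;\mathbb F_2)$ is generated by objects $D$ satisfying
$$D\cong D[i]\oplus D[j]\quad\text{for some } i,j .$$
Up to shifts, this is the relation defining Leavitt's algebra. The idea of using rank obstructions to finite-dimensional modules in this subject appears in [Si] and [La].

**Lemma 4.1.** *A paradoxical domain contains no closed exact Lagrangian. Being paradoxical is preserved by subcritical handle attachment and by taking the product with any Weinstein domain.*

*Proof.* If a module has finite-dimensional cohomology on $D$, that dimension equals twice itself and so is zero. Apply this to $HF(-,L)$ for a closed exact Lagrangian $L$. It vanishes on the generators $D$, hence on all cocores. By (W1) for $\mathcal W^u$, we get $HF(L,L)=0$, which is false. The second assertion follows from (W3) and (W4). ∎

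### 4.1 Fronts and sheaves

View $Q$ as the convex completion of the sector $T^*(S^1\times[-3,3])$, with coordinates $(\theta,z)$ on the base. A closed subanalytic front without vertical tangents, cooriented by $dz$, defines a Legendrian $\Lambda\subset\partial Q$.

Let $\mathrm{Sh}_\Lambda$ be the derived category of compactly supported sheaves of $k$-vector spaces on $S^1\times\mathbb R$ with microsupport at infinity in $\Lambda$. No finiteness condition is imposed on stalks. Apply [GPS2, Theorem 1.1], and then remove the two boundary stops, whose linking discs are the cotangent fibres near $z=\pm3$. This gives:

**(S)** $\mathcal W(Q,\Lambda)^{op}$ embeds fully faithfully in $\mathrm{Sh}_\Lambda$. Up to shift, linking discs corepresent the microstalk functors.

The microstalk at a smooth point of the front is the cone of the map from the stalk just above it to the stalk just below it. We use two local rules [STZ, §3]:

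* At a crossing, the square formed by the four adjacent stalks is homotopy cartesian.
* At a cusp, the composite map across the two strands is a quasi-isomorphism.

The following is a form of the well-known vanishing for stabilised knots.

**Lemma 4.2.** *Let $X'$ be obtained from a four-dimensional Weinstein domain $X$ by attaching a handle along a stabilised Legendrian knot. Then $\mathcal W(X')\simeq\mathcal W(X)$.*

*Proof.* By (W3), it suffices to show that the linking disc of the knot is zero. The stabilisation lies in the standard sector $T^*S^1\times\mathbb C_{\mathrm{Re}\geq0}$ around the original knot. This sector is $Q$ stopped at a horizontal circle. Inclusions of stopped sectors induce functors, so we may work in $\mathcal W(Q,\Lambda)$, where the front of $\Lambda$ consists of that circle and a parallel circle with a zigzag.

For any sheaf in $\mathrm{Sh}_\Lambda$, crossing the three strands of the zigzag gives three consecutive maps $f,g,h$. The two cusps show that $gf$ and $hg$ are quasi-isomorphisms. Hence so are $f$, $g$ and $h$. The microstalk functor is therefore zero, and by (S) so is the linking disc. ∎

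Now consider the two Legendrian knots with fronts
$$\Lambda_1:\ s\mapsto(s,2),\qquad \Lambda_2:\ s\mapsto(2s,\cos s),\qquad s\in\mathbb R/2\pi\mathbb Z .$$
The second front winds twice around the cylinder. It has one transverse crossing and no cusps. Put $\mathcal A=\mathcal W(Q,\Lambda_1\cup\Lambda_2;k)$, and let $D_1,D_2$ be the linking discs.

**Lemma 4.3.** *In $\mathcal A$ we have $D_2\ne0$, and $D_1\cong D_2[i]\oplus D_2[j]$ for some $i,j$.*

*Proof.* A sheaf $\mathcal F\in\mathrm{Sh}_{\Lambda_1\cup\Lambda_2}$ vanishes above $\Lambda_1$ and below $\Lambda_2$. Write $\mathcal F_N,\mathcal F_E,\mathcal F_W,\mathcal F_S$ for its stalks in the four quadrants at the crossing. Since $\mathcal F_S=0$, the crossing rule gives
$$\mathcal F_N\simeq\mathcal F_E\oplus\mathcal F_W,$$
naturally in $\mathcal F$. Up to shift, $\mathcal F_N$ is a microstalk along $\Lambda_1$, while $\mathcal F_E$ and $\mathcal F_W$ are microstalks along $\Lambda_2$. The isomorphism follows from (S) and the Yoneda lemma.

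For non-vanishing, take the constant sheaf on $\{\cos s\le z<2\}$, extended by zero, and push it forward by the double cover $(s,z)\mapsto(2s,z)$. The result belongs to $\mathrm{Sh}_{\Lambda_1\cup\Lambda_2}$ and has microstalk of rank one along $\Lambda_2$. ∎

### 4.2 A non-empty paradoxical surface

Define $U$ by attaching the generalised Weinstein handle $D^*(S^1\times[0,1])$ to $Q$. The two boundary circles of the annulus are attached to $\Lambda_1$ and $\Lambda_2$ by the parametrisations above. This adds one 1-handle and one 2-handle, whose cocore $D$ is a cotangent fibre of the annulus.

The domain $U$ is homotopy equivalent to the presentation complex of
$$\langle a,t\mid tat^{-1}=a^2\rangle .$$
The fronts have no cusps, so the vertical polarisations of the two pieces agree where they are glued. We may therefore use $\mathbb Z$-gradings. Also $H^2(U;\mathbb Z/2)=0$, so there is no choice of background class for the signs.

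**Proposition 4.4.** *$U$ is paradoxical, and $SH^*(U;k)\ne0$ for every field $k$.*

*Proof.* By (W3), $\mathcal W(U)$ is the homotopy pushout of
$$\mathcal A\longleftarrow\mathcal W(T^*\Lambda_1\sqcup T^*\Lambda_2)\longrightarrow\mathcal W\big(T^*(S^1\times[0,1])\big).$$
Both $D_1$ and $D_2$ map to shifts of the generator $D$. So Lemma 4.3 shows that $U$ is paradoxical.

By (W2), it remains to construct a non-zero module over the pushout. The category $\mathcal W(T^*S^1)$ is generated by a fibre, with endomorphism algebra $R=k[\tau^{\pm1}]$ [Ab]. The right-hand arrow is an equivalence on each of the two components. Hence a module over the pushout consists of:

* an $\mathcal A$-module $\mathcal M$;
* a quasi-isomorphism of $R$-modules $\mathcal M(D_1)\simeq\mathcal M(D_2)$, where one side may be twisted by a fixed shift and a fixed automorphism of $R$.

Start with the Yoneda module $\mathcal Y=\hom_{\mathcal A}(-,D_2)$. For $m=1,2$, the cohomology of $\mathcal Y(D_m)$ is $HW^*(D_m,D_2)$. It has at most countable dimension, and it is non-zero by Lemma 4.3.

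This cohomology has an additional grading by homotopy classes of paths from $D_m$ to $D_2$. These classes form a torsor over $\pi_1(Q)=\mathbb Z$. Since $\Lambda_m$ winds $m$ times around $Q$, the element $\tau$ acts invertibly and shifts this grading by $\pm m\neq0$. So in each cohomological degree, $HW^*(D_m,D_2)$ is a *free* $R$-module: a vector space basis of $m$ consecutive graded pieces is an $R$-basis.

Now put
$$\mathcal M=\bigoplus_{e\in\mathbb Z}\ \bigoplus_{\mathbb N}\ \mathcal Y[e].$$
For both $m=1$ and $m=2$, the cohomology of $\mathcal M(D_m)$ is free of countably infinite rank in every degree. This property is unaffected by shifts and by automorphisms of $R$. A complex of $R$-modules with free cohomology is quasi-isomorphic to its cohomology. The required quasi-isomorphism therefore exists, and $\mathcal W(U;k)\ne0$. ∎

### 4.3 Conclusion of the proof

By Lemma 4.1, every paradoxical domain has property 2 of Theorem B. It therefore suffices to construct paradoxical domains with property 1 and the stated topology.

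*Dimension four.* The map $\pi_1(\partial U)\to\pi_1(U)$ is onto. Choose a stabilised Legendrian knot in $\partial U$ representing $t$, and attach a handle along it to obtain $C_2$. This domain is homotopy equivalent to the presentation complex of
$$\langle a,t\mid tat^{-1}a^{-2},\ t\rangle .$$
That is a simply connected 2-complex of Euler characteristic 1, so it is contractible. By Lemma 4.2, $C_2$ is paradoxical. It contains $U$, so it has property 1 by (W2).

*Higher dimensions.* Suppose that $C_n$ has been constructed. The domain $C_n\times D^*S^1$, with corners rounded, is homotopy equivalent to a circle. Attach a Weinstein 2-handle along an isotropic circle generating its fundamental group, and call the result $C_{n+1}$. It is contractible.

The handle is subcritical because $n+1\ge3$, so $C_{n+1}$ is paradoxical by Lemma 4.1. It has property 1 by (W4) and (W2).

For $n\geq3$, the domain $C_n$ is built from its boundary by handles of index at least 3. Its boundary is therefore simply connected, and $C_n$ is diffeomorphic to a ball by the h-cobordism theorem.

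*Other topological types.* Any finite connected 2-complex is homotopy equivalent to a domain obtained from $C_2$ by attaching 1-handles, and then 2-handles along stabilised knots. Such a domain is paradoxical by Lemmas 4.1 and 4.2, and has property 1 by (W2).

Finally, let $X$ be a connected Weinstein domain of dimension $2n\ge6$. It carries a flexible Weinstein structure $X_{\mathrm{flex}}$ [CE], which has zero symplectic cohomology [MS] and hence zero wrapped category. The boundary connected sum $X_{\mathrm{flex}}\natural C_n$ is diffeomorphic to $X$. It is paradoxical by Lemma 4.1 and has property 1 by (W2). This completes the proof of Theorem B. ∎
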